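\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{introdefn}[introthm]{Definition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathfrak B}
\newcommand{\D}{\mathfrak D}
\newcommand{\Lc}{\mathfrak C}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
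\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\Y}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[The kernel of the coarse assembly map]{Asymptotic expanders and the kernel of the coarse assembly map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Asymptotic expanders, Averaging projections, Coarse Novikov conjecture, Roe algebras.}

\begin{abstract}
We determine the kernel of the coarse assembly map for every metric space with bounded geometry. The expanders contained in the space are the vertices of simplicial complexes which enlarge its Rips complexes, and we show that a coarse $K$-homology class has index zero if and only if it vanishes in one of these complexes. The coarse Novikov conjecture is therefore equivalent to a purely topological statement. As applications, we prove this conjecture for spaces without towers of expanders, and we decide exactly when the averaging projection of a sequence of asymptotic expanders lies in the image of the assembly map.
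\end{abstract}

\maketitle

\noindent\textit{Mathematics Subject Classification} (2020): 19K56, 46L80, 51F30, 05C48.

\section{Introduction}

The $K$-theory of the Roe algebra $C^*(X)$ of a metric space $X$ with bounded geometry receives the higher indices of elliptic operators. These indices are organised by the coarse assembly map
\[
\mu\colon KX_*(X)=\varinjlim_R K_*(P_R(X))\longrightarrow K_*(C^*(X)),
\]
where $P_R(X)$ is the Rips complex. The coarse Baum--Connes conjecture for $X$ asks that $\mu$ be bijective. Many geometric applications need only injectivity, which is called the \emph{coarse Novikov conjecture}. Yu proved bijectivity for spaces which coarsely embed into Hilbert space \cite{Yu00}. See \cite{DWY,WXYZ} for extensions of this theorem, and \cite{CWY15} for injectivity in the presence of Property~(H).

Expanders behave differently. The averaging projection $P_X$ of a coarse disjoint union $X=\bigsqcup_nX_n$ of expander graphs belongs to the Roe algebra, and in many cases its class lies outside the image of $\mu$ \cite{Hig99,HLS02,WY12}. Li, Nowak, \v{S}pakula and Zhang \cite{LNSZ} found the geometry behind this projection: $P_X$ is quasi-local precisely when $\{X_n\}$ is a sequence of \emph{asymptotic expanders}. It then lies in the Roe algebra too \cite{KLVZ}, although quasi-local operators in general do not \cite{Oza25,FLZ}. The effect of asymptotic expanders on the assembly map was raised in \cite[Question~7.2]{LNSZ} and studied in \cite{KLVZ}.

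Injectivity of $\mu$ has been proved for several classes of expanders \cite{CTWY,GTY,WY12,Fin14}, but it was recently shown to fail in general \cite{OAI}. The natural problem is now to compute the kernel of $\mu$, and we solve it for all spaces with bounded geometry. The idea is that the averaging projection of an expander behaves like the projection onto a point, so expanders should be admitted as additional points of $X$.

\begin{introdefn}\label{def:intro}
A non-empty finite set $A\subseteq X$ is an \emph{$R$-expander} if for every $F\subseteq A$ with $|F|\le|A|/2$, at least $|F|/2$ points of $A\setminus F$ are within distance $R$ of $F$. Let $W(A,B)$ be the Kantorovich distance between the uniform measures on $A$ and $B$. The \emph{complex of expanders} $\E_R(X)$ has the $R$-expanders as vertices, and $A_0,\dots,A_k$ span a simplex if $W(A_i,A_j)\le R$ for all $i,j$. We set
\[
KE_*(X)=\varinjlim_RK_*(\E_R(X)).
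\]
\end{introdefn}

Singletons are $R$-expanders, and they span the subcomplex $P_R(X)$. So there is a map $\iota\colon KX_*(X)\to KE_*(X)$ induced by inclusions of locally finite simplicial complexes. Our main result is the following.

\begin{introthm}[Proposition \ref{prop:extended} and Theorem \ref{thm:main}]\label{thm:B}
Let $X$ be any metric space with bounded geometry. Averaging projections define a homomorphism $\hat\mu\colon KE_*(X)\to K_*(C^*(X))$ with $\mu=\hat\mu\circ\iota$, and $\hat\mu$ is injective.
\end{introthm}

\begin{introcor}\label{cor:C}
For every metric space $X$ with bounded geometry,
\[
\ker\mu=\ker\big(\iota\colon KX_*(X)\to KE_*(X)\big),
\]
and $\coker\iota$ embeds into $\coker\mu$. In particular, $X$ satisfies the coarse Novikov conjecture if and only if $\iota$ is injective.
\end{introcor}

No operator algebra appears in this criterion. It shows that large expanders alone cannot destroy injectivity: they have to be connected to the points of $X$ through expanders of all intermediate sizes. We say that $X$ \emph{has towers} if for some $R$, the vertices of $\E_R(X)$ which are joined to singletons by edge paths have unbounded cardinality.

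\begin{introthm}[Theorem \ref{thm:towers} and Proposition \ref{prop:examples}]\label{thm:D}
The coarse Novikov conjecture holds for every metric space with bounded geometry which has no towers. This includes all box spaces of finitely generated groups which contain no weakly embedded expander.
\end{introthm}

Theorem \ref{thm:D} covers at once graphs of bounded valency and large girth \cite{WY12}, box spaces of linear groups \cite{GTY}, and coarse disjoint unions with a fibred coarse embedding into Hilbert space \cite{Fin14}. Corollary \ref{cor:C} also settles when the averaging projection obstructs surjectivity, with no hypothesis on girth or embeddability.

\begin{introthm}[Theorem \ref{thm:averaging}]\label{thm:E}
Let $X=\bigsqcup_nX_n$ be a coarse disjoint union of asymptotic expanders, with bounded geometry. Then $[P_X]$ lies in the image of $\mu$ if and only if there is $R$ such that every $X_n$ contains an $R$-expander with at least $|X_n|/2$ points which is joined to a singleton by an edge path in $\E_R(X)$.
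\end{introthm}

We do not determine the whole cokernel of $\mu$; see Question \ref{q:coker}.

Our proof uses a Bott element, as in \cite{Yu00}, and a reduction to finite spaces, as in \cite[Chapter~12]{WY20}. No embedding into Hilbert space is available. Instead we take essentially all $1$-Lipschitz functions as coordinates, and let the Euclidean norm depend on the point $v$ at which the Bott element is evaluated. The minimax theorem provides a norm for which $v$ is far from \emph{every} point of the space, unless $v$ is close to the barycentre of an expander. The index of the Bott element is then carried by such barycentres, so it defines a class in $KE_*(X)$. Lipschitz families depending on a parameter go back to Connes, Gromov and Moscovici \cite{CGM}. Ostrovskii \cite{Ost09} and Tessera \cite{Tes09} used convex duality to characterise coarse non-embeddability. Our formula for the index is a relative of the spectral localiser of Loring and Schulz-Baldes \cite{LSB}.

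Section \ref{sec:prelim} collects background. In Section \ref{sec:complex} we study the complex of expanders and construct $\hat\mu$. Section \ref{sec:inverse} builds a left inverse of $\hat\mu$ for sparse spaces, and Section \ref{sec:inj} deduces Theorem \ref{thm:B}. Applications and examples are given in Section \ref{sec:towers}, and Section \ref{sec:questions} lists some questions.

\section{Preliminaries}\label{sec:prelim}

Throughout, $(X,d)$ has bounded geometry, meaning that $N_X(R)=\sup_x|B(x,R)|$ is finite for all $R$. Subsets carry the induced metric, and $\chi_F$ is the characteristic function of $F$. Recall that a real $1$-Lipschitz function on a subset extends to one on $X$. The \emph{$R$-components} of a space are the classes of the equivalence relation generated by $d(x,y)\le R$. A space is \emph{sparse} if all its $R$-components are finite, for every $R$. Coarse disjoint unions of finite spaces are sparse.

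By \cite[Proposition~3.9 and Theorem~3.11]{LNSZ}, finite spaces $X_n$ with $|X_n|\to\infty$ form a sequence of \emph{asymptotic expanders} if and only if for each $\gamma>0$ there is $R$ such that, for all $n$, any two subsets of $X_n$ with at least $\gamma|X_n|$ points are at distance at most $R$. The \emph{averaging projection} $P_X$ is the sum of the projections onto the constant functions on the $X_n$.

\subsection{Roe algebras}
Let $H$ be a separable infinite-dimensional Hilbert space and $\K=\K(H)$. An operator on $\ell^2(X)\otimes H$ is a matrix $[T_{x,y}]$, and has \emph{propagation} at most $R$ if $T_{x,y}=0$ whenever $d(x,y)>R$. Let $B^*(X)$ be the closure of the bounded operators of finite propagation. The \emph{Roe algebra} $C^*(X)$ is the closure of those among them with compact entries. It is an ideal, and we write $Q^*(X)=B^*(X)/C^*(X)$. Infinite repetition of operators shows that $K_*(B^*(X))=0$, so the boundary map
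\begin{equation}\label{eq:boundary}
\partial\colon K_{i+1}(Q^*(X))\longrightarrow K_i(C^*(X))
\end{equation}
is an isomorphism.

\begin{lem}\label{lem:lc}
If $T\in B^*(X)$ has compact entries, then $T$ is a norm limit of operators $qTq$, where $q=\bigoplus_xq_x$ with $q_x$ finite rank projections on $H$. In particular $T\in C^*(X)$.
\end{lem}

\begin{proof}
Each row and column of $T$ is a norm limit of finite ones, hence compact. Choose $q_x$ with $\sum_x\big(\|(1-q_x)\chi_{\{x\}}T\|+\|T\chi_{\{x\}}(1-q_x)\|\big)<\eps$. Then $\|T-qTq\|<\eps$. If $T'$ has finite propagation and is close to $T$, then $qT'q\in C^*(X)$ is close to $qTq$.
\end{proof}

Put $\ell(T)=\sup_g\|[T\otimes1,g]\|$, where $g$ runs over the bounded $1$-Lipschitz maps from $X$ to matrix algebras $M_k(\C)$, acting on $\ell^2(X)\otimes H\otimes\C^k$. The same definition applies to matrices with entries in any $C^*$-algebra. The pairs at distance at most $R$ can be partitioned into $2N_X(R)$ graphs of partial bijections. Hence
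\begin{equation}\label{eq:lip}
\ell(T)\le 2N_X(R)R\,\|T\|\quad\text{if $T$ has propagation at most $R$.}
\end{equation}

\subsection{$K$-homology and assembly}
For a countable, locally finite simplicial complex $P$, we write $K_*(P)$ for its locally finite $K$-homology. This is functorial for proper maps, invariant under proper homotopies, and takes disjoint unions to products. Let $C_0(P)$ act on $H_P=\ell^2(P_{\mathbb Q})\otimes\ell^2(\N)$, where $P_{\mathbb Q}$ is the set of rational points. Let $\D(P)$ consist of the operators $T$ with $[T,f]$ compact for all $f\in C_0(P)$, and $\Lc(P)$ of those with $fT$ and $Tf$ compact. Paschke duality states that
\[
K_i(P)=K_{i+1}(\D(P)/\Lc(P)).
\]
We use the following standard facts, for which we refer to \cite{HR00}.

\begin{itemize}
\item[(K1)] For a subcomplex $P'$, the map $K_*(P')\to K_*(P)$ is induced by $\D(P')\subseteq\D(P)$. The operators $T\in\D(P)$ with $fT$ compact for all $f\in C_0(P\setminus P')$ form an ideal $\D(P';P)$, and inclusion identifies $K_i(P')$ with $K_{i+1}(\D(P';P)/\Lc(P))$.
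\item[(K2)] Let $G=\C$ if $i=1$ and $G=C_0(\R)$ if $i=0$, and let $g$ generate $K_{i+1}(G)$. Then $K_i(P)$ is generated by the classes $a=\alpha_*(g)$, for $*$-homomorphisms $\alpha\colon G\to\D(P)/\Lc(P)$. If $P$ is finite, $\alpha$ defines an extension
\[
0\to\K\to\mathcal T\to C(P)\otimes G\to0
\]
with a completely positive contractive splitting. The slant product of a class $\tau\in K^0_c(U\times P)$ with $a$ is $\tau/a=\partial(\tau\times g)\in K_i(C_0(U))$, where $\partial$ belongs to this extension tensored with $C_0(U)$.
\item[(K3)] For $P=P_R(X)$, let $D^*(P)$ and $C^*(P)$ be the closures of the finite propagation operators in $\D(P)$ and $\Lc(P)$. Then $D^*(P)/C^*(P)=\D(P)/\Lc(P)$. The map $\mu$ is the resulting boundary map, followed by the isomorphism $K_*(C^*(P))\cong K_*(C^*(X))$ induced by a covering isometry.
\end{itemize}

\subsection{Duality}
Let $V=\C^I$ with $I$ finite and non-empty. For $\xi\in V$ let $c(\xi)\colon\Lambda^{\rm ev}V\to\Lambda^{\rm odd}V$ be the sum of exterior multiplication by $\xi$ and its adjoint. It is real linear in $\xi$, and is a unitary when $|\xi|=1$. We fix a unitary identification of $\Lambda^{\rm odd}V$ with $\Lambda^{\rm ev}V$. A map of vector bundles which is invertible off a compact set defines a class in compactly supported $K$-theory $K^0_c$, and $c$ itself defines the Bott class of $V$.

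Let $U\subseteq V$ be open, and let $RK_*(U)$ be its $K$-homology with compact supports. For a finite complex $P$ and a continuous $f\colon P\to U$, the map $(v,z)\mapsto c(v-f(z))$ defines $\tau_f\in K^0_c(U\times P)$. Poincar\'e duality (see \cite[Part~III, \S10]{Ada}) says that
\begin{equation}\label{eq:PD}
\PD\colon RK_i(U)\longrightarrow K_i(C_0(U)),\qquad \PD(f_*a)=\tau_f/a,
\end{equation}
is a well-defined isomorphism. It is natural for open inclusions. It also carries the isomorphism $RK_*(U)\cong RK_*(U\times\C^{I'})$ to multiplication by the Bott class of $\C^{I'}$.

\section{The complex of expanders}\label{sec:complex}

\subsection{Concentrated measures}
All measures below are finitely supported probability measures on $X$, and $\nu_A$ is the uniform measure on $A$. Put
\[
\sigma(\nu)=\sup_\phi\,(\Var_\nu\phi)^{1/2},\qquad W(\nu,\nu')=\sup_\phi\Big|\int\phi\,d\nu-\int\phi\,d\nu'\Big|,
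\]
where $\phi$ runs over the real $1$-Lipschitz functions. The number $\sigma(\nu)^2$ is the spread constant of Alon, Boppana and Spencer \cite{ABS}. Inside $W$ we write $A$ for $\nu_A$. Taking $\phi=d(\cdot,F)$ gives
\begin{equation}\label{eq:conc}
\nu(F)\,\nu(F')\,d(F,F')^2\le\sigma(\nu)^2\qquad(F,F'\subseteq X),
\end{equation}
and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:dom}
\sigma(\nu')\le\sqrt C\,\sigma(\nu)\ \text{ and }\ W(\nu,\nu')\le\sqrt C\,\sigma(\nu)\quad\text{if }\nu'\le C\nu.
\end{equation}
Let $e_\nu$ be the projection onto the unit vector $\sqrt\nu\in\ell^2(X)$. Inequality \eqref{eq:conc} reads $\|\chi_Fe_\nu\chi_{F'}\|\le\sigma(\nu)/d(F,F')$, so it is a quantitative form of quasi-locality.

The next three statements are uniform versions of results in \cite{KLVZ,LSZ}. We give proofs in the form that we need.

\begin{lem}\label{lem:prune}
Let $0<\gamma\le1/8$ and let $B\subseteq X$ be finite and non-empty. Suppose that any two subsets of $B$ with at least $\gamma|B|$ points are at distance at most $R$. Then $B$ contains an $R$-expander with more than $(1-\gamma)|B|$ points.
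\end{lem}

\begin{proof}
Write $\partial F$ for the set of points of $B\setminus F$ within distance $R$ of $F$. Choose a largest $F\subseteq B$ with $|F|\le|B|/2$ and $|\partial F|\le|F|/2$. At least $|B|/4$ points lie outside $F\cup\partial F$, so $|F|<\gamma|B|$. Put $A=B\setminus F$, and let $E\subseteq A$ satisfy $0<|E|\le|A|/2$.

If $|E\cup F|\le|B|/2$, then $|\partial(E\cup F)|>(|E|+|F|)/2$ by maximality. Since $\partial(E\cup F)\subseteq\partial F\cup(A\cap\partial E)$, we get $|A\cap\partial E|>|E|/2$. Otherwise $|E|>3|B|/8$, so fewer than $|B|/8$ points of $B$ lie outside $E\cup\partial E$. Then $|A\cap\partial E|\ge|A|/2-|B|/8\ge5|B|/16\ge|E|/2$.
\end{proof}

\begin{prop}\label{prop:core}
For $L\ge1$ and $0<\eps\le1/2$ there is $R$ with the following property. If $\sigma(\nu)\le L$, then there is an $R$-expander $A$ with
\[
\nu(A)\ge1-\eps,\qquad W(\nu,A)\le R,\qquad R^{-1}\le|A|\,\nu(x)\le R\ \text{ for all }x\in A.
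\]
\end{prop}

\begin{proof}
Put $\delta=\eps/4$, $t=L/\delta$ and $C=N_X(t)/\delta$. Choose $m>0$ such that $\{x:\nu(x)>m\}$ has measure at most $\delta$, while $F=\{x:\nu(x)\ge m\}$ has measure more than $\delta$. By \eqref{eq:conc}, the $t$-neighbourhood of $F$ has measure at least $1-\delta$. It has at most $N_X(t)/m$ points, so its points of mass less than $m/C$ carry measure at most $\delta$. Hence
\[
B=\{x: m/C\le\nu(x)\le m\}
\]
has $\nu(B)\ge1-3\delta\ge1/2$. It follows that $1/(2C)\le|B|\,\nu(x)\le C$ on $B$.

Put $\gamma=\delta/C$. By \eqref{eq:conc}, subsets of $B$ with at least $\gamma|B|$ points are at distance at most $2CL/\gamma$. Lemma \ref{lem:prune} gives a $(2CL/\gamma)$-expander $A\subseteq B$ with $\nu(B\setminus A)\le C\gamma=\delta$. We have $1/(4C)\le|A|\,\nu(x)\le C$ on $A$, so \eqref{eq:dom} gives $W(\nu,A)\le2L\sqrt C$.
\end{proof}

\begin{lem}\label{lem:gap}
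\begin{enumerate}
\item For each $R$, the variances $\Var_{\nu_A}g$ are uniformly bounded over all $R$-expanders $A$ and all $1$-Lipschitz maps $g$ to Hilbert space.
\item For all $L,\eps>0$ there is $S$ such that if $\sigma(\nu)\le L$, then $e_\nu$ is within $\eps$ of an operator on $\ell^2(\supp\nu)$ of propagation at most $S$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $A$ be an $R$-expander and $N=N_X(R)$. Join points of $A$ at distance at most $R$ by an edge. By Cheeger's inequality, the Laplacian $\Delta$ of this graph has its spectrum in $[1/(8N),2N]$ on the orthogonal complement of the constants. The resulting Poincar\'e inequality gives (1). It also follows that $(1-\Delta/2N)^k$, which has propagation at most $kR$, converges to $e_{\nu_A}$ at a rate depending only on $N$.

For (2), apply Proposition \ref{prop:core} with a small parameter $\eps'$, and put $h=\sqrt{|A|\nu}\,\chi_A$. Then $\|h\|_\infty^2\le R$ and $\|e_\nu-he_{\nu_A}h\|\le2\sqrt{\eps'}$. Now approximate $e_{\nu_A}$ as above.
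\end{proof}

\begin{rem}\label{rem:contains}
By Lemma \ref{lem:prune}, Lemma \ref{lem:gap}(1) and \eqref{eq:conc}, a space contains a sequence of asymptotic expanders if and only if, for some $R$, it contains arbitrarily large $R$-expanders.
\end{rem}

\subsection{Basic properties of the complex}
Let $\E_R(X)$ be as in Definition \ref{def:intro}. A point $z=\sum_Az_AA$ of $\E_R(X)$ determines the measure $\nu_z=\sum_Az_A\nu_A$. For $Y\subseteq X$, the complex $\E_R(Y)$ is a full subcomplex of $\E_R(X)$.

\begin{lem}\label{lem:complex}
\begin{enumerate}
\item Adjacent vertices $A,B$ of $\E_R(X)$ satisfy $|B|\le2N_X(2R)|A|$, and $\E_R(X)$ is locally finite.
\item There is $L_R$ such that $\Var_{\nu_z}g\le L_R^2$ for all $z\in\E_R(X)$ and all $1$-Lipschitz maps $g$ to Hilbert space. In particular $\sigma(\nu_z)\le L_R$ and $\ell(e_{\nu_z})\le2L_R$.
\item For $x\in X$, the function $\psi_x(z)=\nu_z(x)^{1/2}$ belongs to $C_0(\E_R(X))$.
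\item $\E_R(X)$ is the disjoint union of the complexes $\E_R(Y)$, where $Y$ runs over the $R$-components of $X$.
\end{enumerate}
\end{lem}

\begin{proof}
An $R$-expander has a single $R$-component, since a smallest one would otherwise violate the definition. Hence only finitely many $R$-expanders of bounded cardinality meet a given finite set. This gives (3). If $W(A,B)\le R$, then $d(\cdot,A)$ has mean at most $R$ on $B$. So $d(A,B)\le R$, and half of $B$ lies within $2R$ of $A$. This gives (1) and (4).

The means of $g$ over the vertices of a simplex are pairwise within distance $R$. So the variance bound in (2) follows from Lemma \ref{lem:gap}(1). If $g$ is matrix-valued, apply this bound to $x\mapsto g(x)s$ for unit vectors $s$. We get $\|(1-e_{\nu_z})ge_{\nu_z}\|\le L_R$, and likewise for $g^*$.
\end{proof}

\subsection{The extended assembly map}
From now on we choose $H$ to contain the increasing union of the spaces $H_{\E_R(X)}$. Put $P=\E_R(X)$ and consider the projection
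\[
e=[\psi_x\psi_y]_{x,y}\quad\text{on }\ell^2(X)\otimes H_P.
\]
It is a direct sum of copies of the $e_{\nu_z}$, so $e\in B^*(X)$ by Lemma \ref{lem:gap}(2). For $T\in\D(P)$ the entries of $[e,1\otimes T]$ are compact, and for $T\in\Lc(P)$ so are those of $e(1\otimes T)$. By Lemma \ref{lem:lc} we obtain a $*$-homomorphism
\[
\theta\colon\D(P)/\Lc(P)\longrightarrow Q^*(X),\qquad\theta(T)=e(1\otimes T).
\]
It is compatible with enlarging $R$ and with inclusions of subspaces of $X$.

\begin{prop}\label{prop:extended}
The maps $\partial\circ\theta_*$ define a homomorphism $\hat\mu\colon KE_*(X)\to K_*(C^*(X))$, natural for inclusions of subspaces, and $\mu=\hat\mu\circ\iota$.
\end{prop}

\begin{proof}
Only the last claim needs proof. For $P=P_R(X)$, the isometry $s\colon\eta\mapsto\sum_x\delta_x\otimes\psi_x\eta$ covers the coarse equivalence between $P$ and $X$. Conjugation by $s$ maps $D^*(P)$ into $B^*(X)$ and $C^*(P)$ into $C^*(X)$. For $T\in D^*(P)$, the entries $\psi_x[T,\psi_y]$ of $sTs^*-e(1\otimes T)$ are compact. So the induced map of quotients is $\theta$, and (K3) applies.
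\end{proof}

\section{A left inverse for sparse spaces}\label{sec:inverse}

\subsection{Bott fields}
Let $Y\subseteq X$ be finite and non-empty. A \emph{coordinate system} on $Y$ is a finite family $\phi=(\phi_i)_{i\in I}$ of real $1$-Lipschitz functions such that every real $1$-Lipschitz function on $Y$ is, up to an additive constant, uniformly within $1$ of some $\phi_i$. Coordinate systems exist by compactness, and they restrict to coordinate systems on subsets. We regard $\phi$ as a map to $V=\C^I$.

\begin{defn}
A measure $\nu$ on $Y$ is an \emph{$r$-witness} of $v\in V$ if
\[
\int|v_i-\phi_i|^2\,d\nu<r^2\quad\text{for all }i\in I.
\]
Let $U_r\subseteq V$ be the bounded open set of points which have an $r$-witness.
\end{defn}

If $\nu$ and $\nu'$ are $r$-witnesses of the same point, then
\begin{equation}\label{eq:witness}
\sigma(\nu)\le r+1\quad\text{and}\quad W(\nu,\nu')\le2r+2.
\end{equation}

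\begin{lem}\label{lem:pi}
For each $r>0$ there is $S_r$, independent of $Y$ and $\phi$, for which there is a continuous map $\pi\colon U_r\to\E_{2S_r}(Y)$ with the following property: every vertex $A$ with $\pi(v)_A>0$ is within distance $S_r$ of every $r$-witness of $v$.
\end{lem}

\begin{proof}
Take $R$ from Proposition \ref{prop:core} with $L=r+1$ and $\eps=1/2$. For an $R$-expander $A\subseteq Y$, let $O_A$ be the open set of points having an $r$-witness within distance $R$ of $A$. These sets cover $U_r$. Let $\pi$ be given by a subordinate partition of unity. By \eqref{eq:witness} we can take $S_r=R+2r+2$.
\end{proof}

We will repeatedly use the following observation. Suppose that two maps to $\E_R(Y)$ have the property that, at each point, all vertices occurring in either value are within distance $S$ of one measure. Then the maps are linearly homotopic in $\E_{\max\{R,2S\}}(Y)$. We call such maps \emph{close}. In every application, $R$ and $S$ will not depend on $Y$.

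For a continuous $w\colon V\to\Prob(I)$, define the \emph{Bott field}
\begin{equation}\label{eq:field}
\xi_x(v)=\Big(\sqrt{w_i(v)}\,\big(v_i-\phi_i(x)\big)\Big)_{i\in I}\in V\qquad(x\in Y,\ v\in V).
\end{equation}
For fixed $v$, the map $x\mapsto\xi_x(v)$ is $1$-Lipschitz, whatever the weights $w$. The next lemma replaces the coarse embedding in the dual Dirac method.

\begin{lem}\label{lem:weights}
The weights can be chosen so that
\begin{equation}\label{eq:large}
|\xi_x(v)|^2\ge r/4\quad\text{for all }r\ge2,\ v\notin U_r\text{ and }x\in Y.
\end{equation}
\end{lem}

\begin{proof}
Fix $k\ge1$ and $v\notin U_{2^k}$. Since $v$ has no $2^k$-witness, the minimax theorem gives
\[
\max_{w\in\Prob(I)}\ \min_{x\in Y}\ \sum_iw_i|v_i-\phi_i(x)|^2=\min_{\nu\in\Prob(Y)}\ \max_{i\in I}\ \int|v_i-\phi_i|^2\,d\nu\ge4^k.
\]
A maximising $w$ achieves the bound $4^k/2$ on a neighbourhood of $v$, and this condition is convex in $w$. A partition of unity therefore yields a continuous $w^k\colon V\to\Prob(I)$ with
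\[
\sum_iw^k_i(v)|v_i-\phi_i(x)|^2\ge4^k/2\quad\text{for all }v\notin U_{2^k}\text{ and }x\in Y.
\]
Put $w=\sum_{k\ge1}2^{-k}w^k$. If $2^k\le r<2^{k+1}$ and $v\notin U_r$, then $|\xi_x(v)|^2\ge2^k/2\ge r/4$.
\end{proof}

\subsection{The index map}
Let $\Y=(Y_n)$ be a family of pairwise disjoint, finite, non-empty subsets of $X$. For a sequence $D=(D_n)$ of $C^*$-algebras, let $\A[D]$ be the closure in $\prod_n\B(\ell^2(Y_n))\otimes D_n$ of the sequences with uniformly bounded propagation. For $T\in\A[D]$ we write $\ell(T)=\sup_n\ell(T_n)$. Put
\[
C^*(\Y)=\A[\K]\subseteq C^*(X),\qquad KE_*(\Y)=\varinjlim_R\prod_nK_*(\E_R(Y_n)).
\]

Choose a coordinate system and weights satisfying \eqref{eq:large} on each $Y_n$. This gives spaces $V_n$, open sets $U_{n,r}$ and Bott fields $\xi$. With $M_n=\B(\ell^2(Y_n)\otimes\Lambda^{\rm ev}V_n)$, define
\[
\M[D]=\prod_nC_b(V_n,M_n\otimes D_n),\qquad\J_r[D]=\prod_nC_0(U_{n,r},M_n\otimes D_n).
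\]
Let $\J[D]$ be the closure of $\bigcup_r\J_r[D]$, which is an ideal in $\M[D]$. No continuity uniform in $n$ is required. An element of $\M[D]$ whose $n$-th component has norm at most $\eps$ off $U_{n,r}$, for all $n$, is within $\eps$ of $\J_r[D]$.

We embed $\A[D]$ in $\M[D]$ as constant functions, and define a multiplier $u$ of $\M[D]$ by
\[
u_n(v)=\sum_{x\in Y_n}\chi_{\{x\}}\otimes\frac{c(\xi_x(v))}{\max\{1,|\xi_x(v)|\}}.
\]
Let $\kappa_\lambda$ be the radial retraction of $V_n$ onto the ball of radius $\lambda$, which is $1$-Lipschitz. By \eqref{eq:large},
\begin{equation}\label{eq:u}
u_n(v)=\lambda^{-1}c(\kappa_\lambda\xi(v))\quad\text{for }v\notin U_{n,r}\text{ and }1\le\lambda\le\sqrt r/2.
\end{equation}
So off $U_{n,r}$, with $r\ge4$, the operator $u_n(v)$ is unitary and $\|[u_n(v),T_n]\|\le2\ell(T)/\sqrt r$. By \eqref{eq:lip}, $u$ is a unitary multiplier of $\M[D]/\J[D]$ which commutes with $\A[D]$. We obtain a $*$-homomorphism
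\[
\A[D]\otimes C(\T)\longrightarrow\M[D]/\J[D],\qquad T\otimes h\mapsto Th(u).
\]
Take the product with the generator of $K_1(C(\T))$, then apply this homomorphism and the boundary map. Since $K_*(\J[D])=\varinjlim_rK_*(\J_r[D])$, evaluation at each $n$ gives the \emph{index map}
\[
\ind\colon K_i(\A[D])\longrightarrow\varinjlim_r\prod_nK_i(C_0(U_{n,r})\otimes D_n).
\]

The construction is natural in $D$. Moreover, $\A$, $\M$, $\J_r$ and $\J$ all preserve exactness of sequences of extensions with completely positive contractive splittings, since the splittings can be applied entrywise. Hence $\ind$ commutes with the boundary maps of such extensions, and with external products by $K_*(G)$ for commutative $G$. Both statements hold up to signs which depend only on the degrees.

Taking $D_n=\K$ and using \eqref{eq:PD} and Lemma \ref{lem:pi}, we define
\[
\beta_\Y=\pi_*\circ\PD^{-1}\circ\ind\colon K_*(C^*(\Y))\longrightarrow KE_*(\Y).
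\]
This is well defined on the direct limit: for $r\le r'$, an $r$-witness is an $r'$-witness, so any choices of $\pi$ for $r$ and $r'$ are close on $U_{n,r}$.

To compute the index we use a finite-dimensional formula.

\begin{lem}\label{lem:formula}
Let $D_n$ be $C(\Omega_n)$ or $C(\Omega_n)\otimes\K$ with $\Omega_n$ compact, and let $p\in\A[D]$ be a projection with $\ell(p)\le\lambda$.
\begin{enumerate}
\item If $\eta\colon Y_n\to V_n$ is $1$-Lipschitz and $|\eta_x|>\lambda$ for all $x$, then $p_nc(\eta)p_n$ is invertible on the range of $p_n\otimes1$.
\item For $r>4(\lambda+1)^2$, the class $\ind[p]$ is represented, up to a universal sign, by the classes $[p_nc(\xi)p_n]\in K^0_c(U_{n,r}\times\Omega_n)$.
\end{enumerate}
\end{lem}

\begin{proof}
The off-diagonal part of $c(\eta)$ with respect to $p_n$ has norm at most $\lambda$, which is less than $\|c(\eta)^{-1}\|^{-1}$. So the diagonal part is invertible, with inverse bounded by $(\min_x|\eta_x|-\lambda)^{-1}$. This proves (1).

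The image of $[p]$ in $K_1(\M[D]/\J[D])$ is the class of $pup+1-p$. By \eqref{eq:u}, with $\lambda+1$ in place of $\lambda$, and by (1), this element is already invertible modulo $\J_r[D]$. So its boundary is represented by the bundle maps $p_nu_np_n$. Off $U_{n,r}$, the segment from $\kappa_{\lambda+1}\xi$ to $\xi$ consists of fields to which (1) applies. This proves (2).
\end{proof}

\subsection{Naturality}

\begin{prop}\label{prop:natural}
The map $\beta_\Y$ does not depend on the coordinate systems or the weights. If every member of $\Y'$ is contained in a member of $\Y$, then $\beta_{\Y'}$ and $\beta_\Y$ commute with the maps induced by inclusion.
\end{prop}

\begin{proof}
We treat both degrees at once through $K_0(C^*(\Y)\otimes C(\T))$. The argument of Lemma \ref{lem:lc} shows that this algebra has an approximate unit of projections, and it absorbs matrices. So its $K_0$-group is generated by its projections. Each projection is close to a spectral projection $p$ of a self-adjoint element $T$ of finite propagation. We have $\lambda:=\ell(p)<\infty$ by \eqref{eq:lip}, the Cauchy formula and the inequality $\ell((T-\zeta)^{-1})\le\|(T-\zeta)^{-1}\|^2\ell(T)$.

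It suffices to consider such $p$. Fix $r>8(\lambda+1)^2$. By Lemma \ref{lem:formula} we may work on one finite set at a time, and we drop the index $n$ and the factor $\T$.

\emph{Step 1: weights.} The quantity $|\xi_x(v)|^2$ is linear in $w(v)$. So the segment between two choices of weights preserves \eqref{eq:large}, and by Lemma \ref{lem:formula}(1) the class $[pc(\xi)p]\in K^0_c(U_r)$ does not change.

\emph{Step 2: coordinates.} Any two coordinate systems lie in their disjoint union. So it suffices to compare $\phi$ with a larger system $(\phi,\phi')$ indexed by $I\sqcup I'$. Denote the data of the larger system by $U^+_r$, $w^+$ and $\xi^+$. Choose a ball $B\subseteq\C^{I'}$ centred at $0$ so large that $U_r^+\subseteq U_r\times B$ and
\[
\frac{|v'-s\phi'(x)|^2}{2|I'|}>\lambda^2\quad\text{for all }v'\notin B,\ x\in Y,\ s\in[0,1].
\]
Move $w^+$ linearly to the weights equal to $w(v)/2$ on $I$ and to $1/(2|I'|)$ on $I'$. Then replace $\phi'$ by $s\phi'$ and let $s$ decrease to $0$. Throughout, the field is $1$-Lipschitz in $x$ and has norm greater than $\lambda$ off $U_r\times B$. At the end it equals
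\[
\big(\xi_x(v)/\sqrt2,\ v'/\sqrt{2|I'|}\big),
\]
whose second component does not depend on $x$. Hence, in $K^0_c(U_r\times\C^{I'})$, the class $[pc(\xi^+)p]$ is the product of $[pc(\xi)p]$ with the Bott class.

By \eqref{eq:PD}, the projection $\mathrm{pr}\colon U^+_r\to U_r$ therefore carries $\PD^{-1}[pc(\xi^+)p]$ to $\PD^{-1}[pc(\xi)p]$. A witness of $(v,v')$ is a witness of $v$, so $\pi\circ\mathrm{pr}$ and $\pi^+$ are close. Thus both systems give the same value of $\beta_\Y$.

\emph{Step 3: inclusions.} Now let $p$ belong to the family $\Y'$. On a member $Y$ of $\Y$, it is the direct sum of finitely many projections supported on members $Y'\subseteq Y$ of $\Y'$, and the class $[pc(\xi)p]$ is additive. By Step~2 we may use on $Y'$ the restriction of the coordinate system of $Y$. Then $U_r(Y')\subseteq U_r(Y)$. Off $U_r(Y)$, the weights for $Y'$ and for $Y$ both satisfy the bound \eqref{eq:large} at the points of $Y'$. As in Step~1, they give the same class in $K^0_c(U_r(Y))$. Finally, a witness on $Y'$ is a witness on $Y$, so the two maps $\pi$ are close on $U_r(Y')$.
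\end{proof}

\subsection{The composition with assembly}

\begin{prop}\label{prop:composition}
Let $P_n=\E_R(Y_n)$ and $a\in\prod_nK_i(P_n)$. Then $\hat\mu(a)$ is the image of a class $b\in K_i(C^*(\Y))$ with $\beta_\Y(b)=\pm a$ in $KE_i(\Y)$. The sign depends only on $i$.
\end{prop}

\begin{proof}
The functions $z\mapsto e_{\nu_z}$ on the $P_n$ are norm continuous. By Lemma \ref{lem:gap}(2) and partitions of unity, they form a projection $e\in\A[C(P_n)]$, and $\ell(e)\le2L_R$ by Lemma \ref{lem:complex}(2). We first compute its index.

Put $f_n(z)=\int\phi\,d\nu_z\in V_n$. The range of $e_n$ is trivialised by the vectors $\sqrt{\nu_z}$. In this trivialisation, $e_nc(\xi)e_n$ is Clifford multiplication by
\[
\int\xi_x(v)\,d\nu_z(x)=\Big(\sqrt{w_j(v)}\,\big(v_j-f_n(z)_j\big)\Big)_{j\in I}.
\]
For $r>4(2L_R+1)^2$, this vector is non-zero off $U_{n,r}$ by Lemma \ref{lem:formula}(1). It remains non-zero when all the factors $\sqrt{w_j(v)}$ are moved linearly to $1$. Hence, up to the universal sign,
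\begin{equation}\label{eq:inde}
\ind[e]=(\tau_{f_n})_n.
\end{equation}

Put $P=\bigsqcup_nP_n$, so that $\D(P)/\Lc(P)=\prod_n\D(P_n)/\Lc(P_n)$. By additivity and (K2), we may assume that $a=\alpha_*(g)$. The components of $\alpha$ give extensions $0\to\K\to\mathcal T_n\to C(P_n)\otimes G\to0$ representing the $a_n$. The canonical maps $\mathcal T_n\to\B(H)$ give a morphism from the extension
\[
0\to C^*(\Y)\to\A[\mathcal T_n]\to\A[C(P_n)\otimes G]\to0
\]
to $0\to C^*(X)\to B^*(X)\to Q^*(X)\to0$. On the quotients it sends $e\otimes h$ to $\theta(\alpha(h))$. So $\hat\mu(a)$ is the image of $b=\partial([e]\times g)$. As $\ind$ commutes with boundary maps and products, \eqref{eq:inde} and (K2) give
\[
\ind(b)=\pm\big(\partial(\tau_{f_n}\times g)\big)_n=\pm(\tau_{f_n}/a_n)_n.
\]
By \eqref{eq:PD} we get $\beta_\Y(b)=\pm((\pi\circ f_n)_*a_n)_n$. Finally, $\nu_z$ is an $r$-witness of $f_n(z)$ because $r>L_R$, and it is within distance $R$ of every vertex $A$ with $z_A>0$. So $\pi\circ f_n$ is close to the inclusion of $P_n$, uniformly in $n$.
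\end{proof}

\begin{cor}\label{cor:sparse}
For each sparse $Y\subseteq X$ there is a homomorphism $\beta_Y\colon K_*(C^*(Y))\to KE_*(Y)$ with $\beta_Y\circ\hat\mu=\mathrm{id}$. These maps are natural for inclusions of sparse subspaces.
\end{cor}

\begin{proof}
Let $\Y_R$ be the family of $R$-components of $Y$. An operator of propagation at most $R$ is block diagonal for $\Y_R$, so $C^*(Y)$ is the closure of $\bigcup_RC^*(\Y_R)$. By Lemma \ref{lem:complex}(4), $KE_*(Y)=\varinjlim_RKE_*(\Y_R)$. Take the limit of the $\beta_{\Y_R}$, correct it by the sign in Proposition \ref{prop:composition}, and apply Propositions \ref{prop:natural} and \ref{prop:composition}.
\end{proof}

\section{Injectivity of the extended assembly map}\label{sec:inj}

We cut $X$ into annuli and use Mayer--Vietoris sequences, in the manner of \cite{HRY}. Injectivity alone does not pass through such sequences, and this is where the naturality of $\beta$ is needed.

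Fix $x_0\in X$. Put $\rho=d(\cdot,x_0)$ and $\hat\rho(z)=\int\rho\,d\nu_z$. Consider the subsets
\[
J_0=\bigcup_{n\ge0}[(2n)^2,(2n+1)^2],\qquad J_1=\bigcup_{n\ge0}[(2n+1)^2,(2n+2)^2],\qquad J_2=J_0\cap J_1
\]
of $[0,\infty)$, and write $J_j^s$ for their closed $s$-neighbourhoods in $[0,\infty)$. Then $J_0^s\cap J_1^s=J_2^s$, and each space $X_{j,s}=\rho^{-1}(J_j^s)$ is sparse. Let $\E^j_R$ be the full subcomplex of $\E_R(X)$ on the vertices $A$ with $\hat\rho(A)\in J_j^R$.

\begin{lem}\label{lem:truncate}
Inclusion induces isomorphisms $\varinjlim_sKE_*(X_{j,s})\to\varinjlim_RK_*(\E^j_R)$.
\end{lem}

\begin{proof}
Every $R$-expander $A$ has a point at which $|\rho-\hat\rho(A)|\le L_R$. So $\E_R(X_{j,s})\subseteq\E^j_{R'}$ for $R'=\max\{R,s+L_R\}$, and the map is defined.

Conversely, let $A$ be a vertex of $\E^j_R$ and put $s=R+2L_R$. By Chebyshev's inequality, at least half of $A$ lies in $X_{j,s}$. Apply \eqref{eq:dom} and Proposition \ref{prop:core} to the uniform measure on $A\cap X_{j,s}$. We obtain an $R'$-expander $A'\subseteq A\cap X_{j,s}$ with $W(A,A')\le R'$, where $R'$ depends only on $R$. Thus $A\mapsto A'$ is a simplicial map $\E^j_R\to\E_{R+2R'}(X_{j,s})$. Its compositions with the inclusions above, in either order, are contiguous to inclusions after enlarging the parameters. These maps and their linear homotopies are proper by Lemma \ref{lem:complex}(1).
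\end{proof}

\begin{thm}\label{thm:main}
For every metric space $X$ with bounded geometry, $\hat\mu\colon KE_*(X)\to K_*(C^*(X))$ is injective.
\end{thm}

\begin{proof}
Since \eqref{eq:boundary} is an isomorphism, it suffices to show that $\theta_*$ is injective on $KE_*(X)$. We suppress degrees.

Let $Q_j$ be the closure of $\bigcup_sQ^*(X_{j,s})$ in $Q^*(X)$. These are ideals with approximate units $(\chi_{X_{j,s}})_s$. Hence $Q_0+Q_1=Q^*(X)$ and $Q_0\cap Q_1=Q_2$.

For fixed $R$, put $P=\E_R(X)$ and $\D_j=\D(\E^j_R;P)$. Then $\D_0\cap\D_1=\D_2$, since $\E^0_R\cap\E^1_R=\E_R^2$. The function $z\mapsto\sum_{\hat\rho(A)\in J_0}z_A$ vanishes off $\E^0_R$ and equals $1$ off $\E^1_R$. Multiplying by it shows that $\D_0+\D_1=\D(P)$.

We claim that $\theta(\D_j)\subseteq Q_j$. Choose a continuous $h\colon P\to[0,1]$ which equals $1$ on $\E^j_R$ and vanishes at $z$ unless $\hat\rho(z)\in J_j^{2R+1}$. For $T\in\D_j$ we have $(1-h)T\in\Lc(P)$, so $\theta(T)=\theta(hT)$. By Lemma \ref{lem:complex}(2) and Chebyshev's inequality,
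\[
\|(1-\chi_{X_{j,s}})\,e\,(1\otimes h)\|\le\frac{L_R}{s-2R-1}\longrightarrow0\quad\text{as }s\to\infty,
\]
and the claim follows.

So $\theta$ induces a morphism of Mayer--Vietoris sequences. Put $\mathsf A=KE_*(X)$, $\mathsf A_j=\varinjlim_RK_*(\E^j_R)$, $\mathsf B=K_*(Q^*(X))$ and $\mathsf B_j=K_*(Q_j)$. Using (K1) and letting $R\to\infty$, we obtain a commutative diagram with exact rows
\[
\begin{array}{ccccccc}
\mathsf A_2&\longrightarrow&\mathsf A_0\oplus\mathsf A_1&\longrightarrow&\mathsf A&\longrightarrow&\mathsf A_2\\
\downarrow&&\downarrow&&\downarrow&&\downarrow\\
\mathsf B_2&\longrightarrow&\mathsf B_0\oplus\mathsf B_1&\longrightarrow&\mathsf B&\longrightarrow&\mathsf B_2
\end{array}
\]
whose vertical maps are $\theta_*$. By Lemma \ref{lem:truncate} and Corollary \ref{cor:sparse}, the maps $\beta_j=\varinjlim_s\beta_{X_{j,s}}\circ\partial$ are left inverses of $\mathsf A_j\to\mathsf B_j$. They commute with the two leftmost horizontal arrows.

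Let $a\in\mathsf A$ with $\theta_*(a)=0$. Since $\mathsf A_2\to\mathsf B_2$ is injective, $a$ maps to zero in $\mathsf A_2$, so it comes from some $(a_0,a_1)$. Then $(\theta_*a_0,\theta_*a_1)$ comes from some $b\in\mathsf B_2$. Applying the left inverses, we see that $(a_0,a_1)$ comes from $\beta_2(b)\in\mathsf A_2$. Hence $a=0$.
\end{proof}

This completes the proof of Theorem \ref{thm:B}. Corollary \ref{cor:C} follows at once from $\mu=\hat\mu\circ\iota$.

\section{Towers of expanders and averaging projections}\label{sec:towers}

\subsection{Spaces without towers}

\begin{thm}\label{thm:towers}
If $X$ has no towers, then $\mu$ is injective. If moreover $X$ is sparse and contains a sequence of asymptotic expanders, then $\mu$ is not surjective.
\end{thm}

\begin{proof}
Let $\E'_R$ be the union of the components of $\E_R(X)$ which contain a singleton. Its vertices have cardinality at most some $S$, hence diameter at most $RS$. Choosing a point in each vertex gives a proper simplicial map $\E'_R\to P_{R+2RS}(X)$ which extends the inclusion of $P_R(X)$. Also, $K_*(\E'_R)$ is a direct summand of $K_*(\E_R(X))$. So $\iota$ is injective, and Corollary \ref{cor:C} applies.

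For the second claim, Remark \ref{rem:contains} gives distinct $R$-expanders $A_n$ with $|A_n|\to\infty$. Let $a=\sum_n[A_n]\in K_0(\E_R(X))$. For $R'\ge R$, the components of $\E_{R'}(X)$ are finite complexes by Lemma \ref{lem:complex}(4). For large $n$, the component of $A_n$ contains no singleton. The class $a$ has positive index on this component, whereas every class coming from $P_{R'}(X)$ vanishes on it. So $\iota$ is not surjective, and by Corollary \ref{cor:C} neither is $\mu$.
\end{proof}

\begin{prop}\label{prop:examples}
The space $X$ has no towers in each of the following cases.
\begin{enumerate}
\item For all $R$ and $C$ there is $S\ge1$ such that no $R$-expander has cardinality in $(S,CS]$.
\item $X$ is sparse, and for each $R$ there is $S\ge1$ such that, for every $S'$, only finitely many $R$-expanders have cardinality in $(S,S']$.
\item $X$ is a box space of a finitely generated group with no weakly embedded expander, or a coarse disjoint union of finite graphs with bounded valency and girth tending to infinity, or a sparse space with a fibred coarse embedding into Hilbert space.
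\end{enumerate}
\end{prop}

\begin{proof}
Put $C=2N_X(2R)$. By Lemma \ref{lem:complex}(1), an edge path from a singleton to a vertex with more than $S$ points passes through a vertex with cardinality in $(S,CS]$. This proves (1). In case (2), only finitely many components of $\E_R(X)$ contain such a vertex, and each of them is finite.

We reduce (3) to (2). An $R$-expander with at most $S'$ points has diameter at most $RS'$. So, with finitely many exceptions, it is isometric to a subset of the group, or to a subset of a tree of bounded valency, or it maps to Hilbert space with control functions independent of $S'$. In the first case its cardinality is bounded in terms of $R$ by hypothesis. In the other two cases the same follows from bounded geometry and the Poincar\'e inequality in the proof of Lemma \ref{lem:gap}, since trees coarsely embed into Hilbert space.
\end{proof}

\subsection{The class of the averaging projection}
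We regard $P_X$ as an element of $C^*(X)$ by tensoring it with a rank one projection on $H$. Here we use that $P_X$ lies in the uniform Roe algebra for every sequence of asymptotic expanders with bounded geometry \cite{KLVZ}.

\begin{thm}\label{thm:averaging}
Let $X=\bigsqcup_nX_n$ be a coarse disjoint union of asymptotic expanders, with bounded geometry. The following are equivalent:
\begin{enumerate}
\item $[P_X]$ lies in the image of $\mu$;
\item there is $R$ such that every $X_n$ contains an $R$-expander $A_n$ with $|A_n|\ge|X_n|/2$ which is joined to a singleton by an edge path in $\E_R(X)$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{lem:prune} there are $R_0$-expanders $B_n\subseteq X_n$ with $|B_n|>7|X_n|/8$. Put $a=\sum_n[B_n]\in KE_0(X)$. This class is represented by a direct sum of Fredholm operators of index one, placed at the vertices $B_n$. So $\hat\mu(a)$ is the class of $\sum_ne_{\nu_{B_n}}$. This projection is within $1/\sqrt8$ of $P_X$, so $\hat\mu(a)=[P_X]$. By Theorem \ref{thm:main}, condition (1) holds if and only if $a$ lies in the image of $\iota$.

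The components of $\E_R(X)$ are finite complexes. As in the proof of Theorem \ref{thm:towers}, if $a$ comes from $P_R(X)$, then the component of each $B_n$ contains a singleton. Conversely, if each $B_n$ is joined to a singleton $\{x_n\}$, then $a=\iota(\sum_n[x_n])$. It remains to note that for $A_n$ as in (2) we have $|A_n\cap B_n|\ge3|X_n|/8$, so the distances $W(A_n,B_n)$ are bounded by \eqref{eq:dom}.
\end{proof}

\subsection{Two examples}
Fix expander graphs of all cardinalities, with uniform bounds on valency and expansion. If such a graph is a subgraph of $X$, it is an $R$-expander for a uniform $R$. Suppose that $G$ and $G'$ are two of them, and that $G\to G'$ is a surjection which is at most two-to-one and moves points by at most $1$. Then $W(G,G')$ is uniformly bounded, by \eqref{eq:dom}.

\begin{ex}
Let $X_n$ consist of expander graphs $G_0,\dots,G_n$ with $|G_j|=2^j$, with edges added along two-to-one maps $G_{j+1}\to G_j$. All but a fraction $2^{-k}$ of $X_n$ lies within distance $k$ of $G_n$, so the $X_n$ are asymptotic expanders. The path $G_n,G_{n-1},\dots,G_0$ shows that $[P_X]$ lies in the image of $\mu$.
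\end{ex}

The failure of the coarse Novikov conjecture is due to \cite{OAI}. We include an example only to show how a class in the kernel is seen in the complex of expanders.

\begin{ex}
Fix a finite symmetric generating set of $\mathrm{SL}_3(\Z)$, and let $n\ge2$. For a large prime $p$, the Cayley graph $G$ of $\mathrm{SL}_3(\mathbb F_p)$ is an expander, with edges given by right multiplication. Choose $g=\mathrm{diag}(t,t^{-1},1)\in G$ such that for $0<|k|\le n$, the trace of $g^k$ differs from the trace of every element of word length at most $n$. This excludes a number of values of $t$ which is bounded independently of $p$. Let $G_0=G$, and let $G_1,\dots,G_m$ be expander graphs with $|G_{j+1}|=\lceil|G_j|/2\rceil$ and $|G_m|=1$.

Over each point $z$ of the grid $\{z\in\Z^2:\|z\|_\infty\le n+m\}$, place a copy of $G_j$ with $j=\max\{0,\|z\|_\infty-n\}$. Join the fibres over neighbouring points by edges along the identity map, or along a surjection $G_j\to G_{j+1}$ which is at most two-to-one. We make one exception: from the fibre over $(i,0)$ to that over $(i,1)$, for $1\le i\le n$, use left multiplication by $g$. Call the resulting graph $X_n$, and let $X$ be the coarse disjoint union.

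The fibres over the boundary of the grid are points, and form a loop in $X_n$. Sending $z$ to its fibre extends this loop to a disc in $\E_R(X_n)$, with $R$ independent of $n$. So the class $a\in KX_1(X)$ of these loops satisfies $\iota(a)=0$, and therefore $\mu(a)=0$.

On the other hand, consider a closed path in $X_n$ of length at most $n$ whose projection has winding number $k\ne0$ about $(\frac12,\frac12)$. It stays over $\{\|z\|_\infty\le n\}$, so $g^kx\gamma=x$ for some $x\in G$ and some $\gamma$ of length at most $n$. This contradicts the choice of $g$. Hence, for $3r\le n$, the winding number defines a class in $H^1(P_r(X_n);\Z)$ which takes the value $\pm1$ on the boundary loop. It follows that $a$ has infinite order.
\end{ex}

\section{Open questions}\label{sec:questions}

Corollary \ref{cor:C} accounts for the part of $\coker\mu$ which comes from averaging projections. A Roe algebra can also contain twisted versions of these, such as the Kazhdan projections of non-trivial representations, and they play no role in $KE_*(X)$.

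\begin{question}\label{q:coker}
Is there a coefficient system on $\E_R(X)$, recording such projections, for which the extended assembly map is an isomorphism for a large class of spaces containing expanders?
\end{question}

The index map relies on the estimate \eqref{eq:lip} for matrix-valued functions. Quasi-locality only controls commutators with scalar functions, so our argument does not apply to the quasi-local algebra $C^*_q(X)$.

\begin{question}
Is there a geometric description of the kernel of $KX_*(X)\to K_*(C^*_q(X))$?
\end{question}

Finally, a countable group $\Gamma$ acts properly on each $\E_R(\Gamma)$.

\begin{question}
Does Corollary \ref{cor:C} have an equivariant analogue, which describes the kernel of the Baum--Connes assembly map for $\Gamma$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Ada} J.~F. Adams, \emph{Stable homotopy and generalised homology}, University of Chicago Press, 1974.

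\bibitem{ABS} N. Alon, R. Boppana and J. Spencer, An asymptotic isoperimetric inequality, \emph{Geom. Funct. Anal.} 8 (1998).

\bibitem{CTWY} X. Chen, R. Tessera, X. Wang and G. Yu, Metric sparsification and operator norm localization, \emph{Adv. Math.} 218 (2008).

\bibitem{CWY15} X. Chen, Q. Wang and G. Yu, The coarse Novikov conjecture and Banach spaces with Property (H), \emph{J. Funct. Anal.} 268 (2015).

\bibitem{CGM} A. Connes, M. Gromov and H. Moscovici, Group cohomology with Lipschitz control and higher signatures, \emph{Geom. Funct. Anal.} 3 (1993).

\bibitem{DWY} J. Deng, Q. Wang and G. Yu, The coarse Baum--Connes conjecture for certain relative expanders, arXiv:2102.10617.

\bibitem{Fin14} M. Finn-Sell, Fibred coarse embeddings, a-T-menability and the coarse analogue of the Novikov conjecture, \emph{J. Funct. Anal.} 267 (2014).

\bibitem{FLZ} B. Fu, K. Li and J. Zhang, Quasi-locality and weak containment for Roe algebras, arXiv:2611.21255.

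\bibitem{GTY} E. Guentner, R. Tessera and G. Yu, Operator norm localization for linear groups and its applications to $K$-theory, \emph{Adv. Math.} 226 (2011).

\bibitem{Hig99} N. Higson, Counterexamples to the coarse Baum--Connes conjecture, preprint, 1999.

\bibitem{HLS02} N. Higson, V. Lafforgue and G. Skandalis, Counterexamples to the Baum--Connes conjecture, \emph{Geom. Funct. Anal.} 12 (2002).

\bibitem{HR00} N. Higson and J. Roe, \emph{Analytic $K$-homology}, Oxford University Press, 2000.

\bibitem{HRY} N. Higson, J. Roe and G. Yu, A coarse Mayer--Vietoris principle, \emph{Math. Proc. Cambridge Philos. Soc.} 114 (1993).

\bibitem{KLVZ} A. Khukhro, K. Li, F. Vigolo and J. Zhang, On the structure of asymptotic expanders, \emph{Adv. Math.} 393 (2021).

\bibitem{LNSZ} K. Li, P. Nowak, J. \v{S}pakula and J. Zhang, Quasi-local algebras and asymptotic expanders, \emph{Groups Geom. Dyn.} 15 (2021), 655--682. Numbering as in arXiv:1908.07814.

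\bibitem{LSZ} K. Li, J. \v{S}pakula and J. Zhang, Measured asymptotic expanders and rigidity for Roe algebras, \emph{Int. Math. Res. Not.} (2023).

\bibitem{LSB} T. Loring and H. Schulz-Baldes, The spectral localizer for even index pairings, \emph{J. Noncommut. Geom.} 14 (2020).

\bibitem{OAI} OpenAI, A counterexample to the coarse Novikov conjecture, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Ost09} M. Ostrovskii, Coarse embeddability into Banach spaces, \emph{Topology Proc.} 33 (2009).

\bibitem{Oza25} N. Ozawa, Embeddings of matrix algebras into uniform Roe algebras and quasi-local algebras, \emph{J. Eur. Math. Soc.} (2025), doi:10.4171/JEMS/1672.

\bibitem{Tes09} R. Tessera, Coarse embeddings into a Hilbert space, Haagerup property and Poincar\'e inequalities, \emph{J. Topol. Anal.} 1 (2009).

\bibitem{WXYZ} J. Wang, Z. Xie, G. Yu and B. Zhu, $\ell^p$-coarse Baum--Connes conjecture for $\ell^q$-coarse embeddable spaces, arXiv:2411.15070.

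\bibitem{WY12} R. Willett and G. Yu, Higher index theory for certain expanders and Gromov monster groups, I, \emph{Adv. Math.} 229 (2012).

\bibitem{WY20} R. Willett and G. Yu, \emph{Higher index theory}, Cambridge University Press, 2020.

\bibitem{Yu00} G. Yu, The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space, \emph{Invent. Math.} 139 (2000).

\end{thebibliography}

\end{document}
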